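\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}

\title{On the smoothness of the surface tension of convex integer-valued random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sheffield conjectured that a planar integer-valued random surface with periodic, convex, nearest-neighbour interactions has an infinitely differentiable surface tension away from the dual of its period lattice. We disprove this conjecture. For an explicit potential, the surface tension is not $C^7$ at a half-integer slope where the surface is rough.

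The example is a six-vertex model with $b=c$. Throughout the regime $\Delta=\cos\gamma\in(-1,1)$, we find the leading singularity of the six-vertex free energy at zero polarization. It has order $4\pi/\gamma-2$, and it is absent exactly when $\pi/\gamma$ is an integer.

The proofs combine the rigorous Bethe ansatz with a Wiener--Hopf factorization.
\end{abstract}

\section{Introduction}

The surface tension $\sigma(u)$ of a random surface is the free energy per site of configurations with average slope $u$. It determines limit shapes, and its singularities mark phase transitions as the slope varies. Sheffield~\cite{She05} developed a general theory for \emph{simply attractive} models, which have convex nearest-neighbour gradient interactions invariant under a lattice $\cL$. For integer heights in two dimensions he proved that $\sigma$ is strictly convex and that localized phases occur only at slopes in the dual lattice $\tilde\cL$. For periodic dimer models, $\sigma$ is moreover smooth away from $\tilde\cL$~\cite{KOS06}. Sheffield conjectured that the same is true of every such model~\cite[Section 10.1.1]{She05}.

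We test the conjecture on the six-vertex model with weights $a,b,c>0$, whose behaviour depends on
\[
\Delta:=\frac{a^2+b^2-c^2}{2ab}.
\]
Two regimes are relevant here:
\begin{itemize}
\item $\Delta<-1$, the \emph{antiferroelectric phase}. The height function is localized, as shown by Glazman and Peled~\cite{GP23}, and the free energy has a corner at zero polarization~\cite{DKKMT22}.
\item $-1\le\Delta<1$, the \emph{disordered phase}. The free energy is quadratic to leading order at zero polarization~\cite{DKKMT22}.
\end{itemize}
We show that a trace of the antiferroelectric corner survives in the disordered phase, and that it reaches the class of simply attractive models. Our main results are:
\begin{itemize}
\item Simply attractive potentials: there is an explicit family whose surface tension is not smooth at an interior slope outside $\tilde\cL$. Sheffield's conjecture is therefore false.
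\item Six-vertex model: for $-1<\Delta<1$, the free energy is analytic at zero polarization if and only if $\Delta=\cos(\pi/n)$ for an integer $n\ge2$. For all other $\Delta$ we determine the order and sign of the leading singular term.
\end{itemize}
The exceptional values include $\Delta=0$ (dimers) and $\Delta=\frac12$ (square ice). The singularity is thus invisible in these two classical examples of the theory, but present at every value between them.

The exponent of the singularity goes back to Yang and Yang~\cite{YY66}, and Sheffield already noted that certain six-vertex models are simply attractive. Our contribution is to prove that the singular term is present, and to exhibit it at a slope which is not in the dual lattice of the model. We treat one slope in a solvable family. The stronger statements that we expect for general potentials remain open; see Section~\ref{sec:open}.

\section{Results}

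\subsection{Simply attractive potentials}

We follow the definitions of~\cite[Chapter 1]{She05}. A \emph{simply attractive potential} $\Phi$ assigns to every edge $xy$ of $\Z^2$, directed upwards or to the right, a convex function $V_{xy}\colon\R\to[0,\infty]$ which tends to infinity at $\pm\infty$. The assignment is invariant under a full-rank sublattice $\cL\subset\Z^2$. The energy of $\phi\colon\Z^2\to\Z$ is $\sum V_{xy}(\phi(y)-\phi(x))$.

The \emph{surface tension} $\sigma_\Phi(u)$ is the infimum of the specific free energy over $\cL$-invariant gradient measures of slope $u$. Write $U_\Phi$ for the interior of $\{\sigma_\Phi<\infty\}$, and
\[
\tilde\cL:=\{u\in\R^2\colon u\cdot x\in\Z\text{ for all }x\in\cL\}.
\]
The conjecture states that $\sigma_\Phi$ is $C^\infty$ on $U_\Phi\setminus\tilde\cL$.

Take $\cL:=\{(i,j)\in\Z^2\colon i+j\text{ is even}\}$. For $\beta>0$, define $\Phi_\beta$ as follows, with $V=\infty$ at all values not listed:
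\begin{itemize}
\item on vertical edges, $V(t)=0$ for $t\in[0,1]$;
\item on horizontal edges whose left endpoint is in $\cL$, $V(0)=0$;
\item on the other horizontal edges, $V(t)=\beta|t|$ for $t\in[-1,1]$.
\end{itemize}
Contracting the edges of the second kind turns this into a translation-invariant convex nearest-neighbour model on the triangular lattice.

\begin{theorem}[Failure of smoothness]\label{thm:main}
Let $\beta>0$ and
\[
p:=\frac{4\pi}{\arccos(e^{-\beta}/2)}-2\in(6,10).
\]
The slope $(0,\frac12)$ belongs to $U_{\Phi_\beta}\setminus\tilde\cL$, and $\sigma_{\Phi_\beta}$ is not of class $C^{\lceil p\rceil}$ in any neighbourhood of it. In particular, it is not $C^7$ when $\beta\ge\log3$.
\end{theorem}

By~\cite[Chapter 9]{She05}, the phase of slope $(0,\frac12)$ is unique and rough. The singularity is therefore not caused by a facet or by phase coexistence. For comparison, the surface tension of real-valued surfaces with uniformly convex, sufficiently regular potentials was shown to be $C^2$ in~\cite{AW22}. Differentiability at zero slope for integer heights, and its relation to the roughening transition, is studied in~\cite{DL26}.

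\begin{remark}
The case $\beta=\log2$ needs no weights. Add a path of length two along the same diagonal of every face of $\Z^2$. Uniform homomorphisms from the resulting graph to $\Z$ are then equivalent to $\Phi_\beta$, because the new vertex has two possible heights if its neighbours agree and one otherwise.
\end{remark}

\subsection{The six-vertex free energy}

Consider the torus with $N$ columns and $M$ rows, with $N$ even. Let $Z^{(n)}_{N,M}$ be the six-vertex partition function restricted to configurations having $n$ up arrows in each row of vertical edges. Put
\[
f_N^{(n)}:=\lim_{M\to\infty}\tfrac1{NM}\log Z^{(n)}_{N,M},\qquad
f(m):=\lim_{N\to\infty,\ n/N\to m}f_N^{(n)}\quad(m\ne\tfrac12),
\]
and define $f(\frac12)$ by continuity. These limits are computed in~\cite{DKKMT22}, as recalled in Section~\ref{sec:input}. Reversing all arrows gives $f(m)=f(1-m)$. A reflection in a vertical line shows that $f$ is symmetric in $a$ and $b$.

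For $-1<\Delta<1$, define $\gamma,\zeta,\theta\in(0,\pi)$ and $\eta$ by
\begin{equation}\label{eq:param}
\Delta=\cos\gamma,\qquad \zeta=\pi-\gamma,\qquad \eta=\tfrac{\theta\zeta}{\pi},\qquad
a:b:c=\sin(\zeta-\eta):\sin\eta:\sin\zeta .
\end{equation}

\begin{theorem}[Singularity at zero polarization]\label{thm:6v}
Let $-1<\Delta<1$, and set $p:=4\pi/\gamma-2$ and $D(s):=f(\frac12)-f(\frac12-s)$. There is an even function $P$, analytic near $0$, with $P(s)=\gamma\sin\theta\,s^2+O(s^4)$, such that the following holds as $s\to0$.
\begin{enumerate}
\item If $p\in4\Z+2$, that is, if $\pi/\gamma$ is an integer, then $D=P$ near $0$.
\item If $p\in4\Z$, then $D(s)=P(s)-(\kappa+o(1))\,|s|^p\log(1/|s|)$.
\item If $p\notin2\Z$, then $D(s)=P(s)+(\kappa+o(1))\cot(\pi p/4)\,|s|^p$.
\end{enumerate}
Here $\kappa>0$ depends only on $\gamma$ and $\theta$.
\end{theorem}

The exponent $p$ decreases to $2$ as $\Delta\downarrow-1$, so the singularity becomes stronger on approaching the antiferroelectric phase.

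The quadratic behaviour of $D$ was proved by Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia~\cite{DKKMT22}. For the ground state energy of the XXZ chain, a correction of order $|s|^p$ appears in the Wiener--Hopf analysis of~\cite{YY66}, whose method we follow. In the physics literature it is attributed to Umklapp scattering, and its amplitude has been computed; see~\cite{Luk98,SB06}.

Let $\sigma$ be the surface tension of the six-vertex model, defined in Section~\ref{sec:corr}. In our convention, zero polarization is the slope $u_*:=(\frac12,\frac12)$.

\begin{corollary}\label{cor:sigma}
If $-1<\Delta<1$ and $\pi/\gamma$ is not an integer, then $\sigma$ is not of class $C^{\lceil p\rceil}$ in any neighbourhood of $u_*$.
\end{corollary}

\subsection{Overview of the proofs}

\paragraph{The period lattice.} The usual six-vertex height function has increments $\pm1$. Only parity-preserving translations act on it, and zero slope belongs to the dual lattice. After adding a linear function and halving, the increments lie in $\{0,1\}$, all translations act, and zero polarization becomes the half-integer slope $u_*$. In these variables $a$ and $b$ are interactions along the two diagonals of a face. When $b=c\ge a$, one of them vanishes and the other is convex. This gives $\Phi_\beta$.

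\paragraph{The free energy.} Near zero polarization the Bethe roots fill a long interval $[-Q,Q]$. Both $s$ and $D$ are determined by a Wiener--Hopf equation at one endpoint, perturbed by the influence of the other endpoint. Most of this influence is a power series in $e^{-\pi Q/\zeta}$ and contributes to $P$. The first term of a different kind has rank one. Its relative effect on $D$ is not twice its relative effect on $s$, so it survives when $Q$ is eliminated.

\paragraph{The surface tension.} The function $-f$ is the minimum of $\sigma$ over one coordinate of the slope. The Hessian of $\sigma$ at $u_*$, if it exists, is non-degenerate. Smoothness of $\sigma$ would therefore pass to $f$.

\section{Correspondence with the six-vertex model}\label{sec:corr}

Call $H\colon\Z^2\to\Z$ a \emph{height function} if $H(x+e_i)-H(x)\in\{0,1\}$ for all $x$ and $i=1,2$. Give the face with lower left corner $x$ the weight
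\[
\begin{cases}
a&\text{if }H(x+e_1)\ne H(x+e_2),\\
b&\text{if }H(x+e_1+e_2)-H(x)\ne1,\\
c&\text{otherwise.}
\end{cases}
\]
Up to a constant, $H$ has six possible restrictions to a face, two for each weight.

Orient the dual of a horizontal edge upwards if $H$ increases along that edge, and downwards otherwise. Orient the dual of a vertical edge to the left if $H$ increases along it, and to the right otherwise. This is a weight-preserving bijection between height functions modulo constants and six-vertex configurations.

For $u\in(0,1)^2$, let $Z_N(u)$ be the total weight of height functions on $\{0,\dots,N\}^2$ which equal $\lfloor u\cdot x\rfloor$ on the boundary. The model is a bounded finite-range perturbation of square ice. Hence, by~\cite[Chapters 4 and 6]{She05} (see also~\cite{LT24}), the limit
\[
\sigma(u):=-\lim_{N\to\infty}N^{-2}\log Z_N(u)
\]
exists, is finite and convex, and equals the infimum of the specific free energy over translation-invariant gradient measures of slope $u$. Exchanging the two coordinates, and reversing all arrows, give
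\begin{equation}\label{eq:sym}
\sigma(u_1,u_2)=\sigma(u_2,u_1)=\sigma(1-u_1,1-u_2).
\end{equation}

\begin{lemma}\label{lem:brick}
Let $a=e^{-\beta}$ and $b=c=1$. Then $\sigma_{\Phi_\beta}(u)=\frac12\sigma(u_1+u_2,u_2-u_1)$ whenever the argument of $\sigma$ lies in $(0,1)^2$.
\end{lemma}

\begin{proof}
The vectors $g_1=(1,1)$ and $g_2=(-1,1)$ form a basis of $\cL$. A function $\phi$ of finite energy satisfies $\phi(x+e_1)=\phi(x)$ for $x\in\cL$. It is therefore determined by $H(i,j):=\phi(ig_1+jg_2)$.

Fix $x\in\cL$. The increments of $\phi$ along the vertical edges starting at $x+e_1$ and at $x$ are $\phi(x+g_1)-\phi(x)$ and $\phi(x+g_2)-\phi(x)$, respectively. So the vertical constraints say exactly that $H$ is a height function. The horizontal edge starting at $x+e_1$ has energy $\beta|\phi(x+g_1-g_2)-\phi(x)|$, and its constraint holds automatically. These edges produce the weight $e^{-\beta}$ on the faces where $H(y+e_1)\ne H(y+e_2)$.

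Thus $\phi\mapsto H$ is an energy-preserving bijection which identifies $\cL$-invariant measures with $\Z^2$-invariant ones. It sends the slope $u$ to $(u\cdot g_1,u\cdot g_2)$, and there are two sites of $\phi$ for each site of $H$.
\end{proof}

\section{Input from the Bethe ansatz}\label{sec:input}

In this section and the next, assume $-1<\Delta<1$ and, without loss of generality, $a\ge b$. Then $\eta\le\zeta/2$ in~\eqref{eq:param}. For $\alpha\in(0,2\pi)$ put
\[
k_\alpha(x):=\frac1\pi\,\frac{\sin\alpha}{\cosh2x-\cos\alpha},\qquad K:=k_{2\zeta},\qquad\xi:=k_\zeta,
\]
and let
\[
L(x):=\frac12\log\frac{\cosh2x-\cos(\zeta+2\eta)}{\cosh2x-\cos(\zeta-2\eta)}
=\frac\pi2\int_{\zeta-2\eta}^{\zeta+2\eta}k_\alpha(x)\,d\alpha .
\]
The following is taken from~\cite[Sections 1.3 and 1.4]{DKKMT22}, where the last formula is derived from Theorems 3--5. It builds on~\cite{YY66,DGK14,Koz18}.

\begin{proposition}[Bethe ansatz]\label{prop:BA}
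For every $Q\ge0$, the equation
\begin{equation}\label{eq:BE}
\rho(x)+\int_{-Q}^QK(x-x')\rho(x')\,dx'=\xi(x),\qquad x\in\R,
\end{equation}
has a unique solution. For every $m\in[0,\frac12)$ there is a unique $Q=Q(m)$ for which $\int_{-Q}^Q\rho=m$. There is a constant $C$ such that, for large even $N$, for $n\le N/2-C$ and for $Q=Q(n/N)$,
\[
f_N^{(n)}=\log a+\int_{-Q}^QL\rho+O(1/N).
\]
\end{proposition}

The solution $\rho$ is even by uniqueness. It is bounded and integrable by~\eqref{eq:BE}. We now rewrite the equation on the complement of $[-Q,Q]$.

With the convention $\hat F(t)=\int e^{-itx}F(x)\,dx$, one has $\hat k_\alpha(t)=\sinh((\pi-\alpha)t/2)/\sinh(\pi t/2)$. It follows that
\[
1+\hat K(t)=\frac{2\sinh(\gamma t/2)\cosh(\zeta t/2)}{\sinh(\pi t/2)}>0,\qquad
\hat L(t)=\frac{2\pi\sinh(\gamma t/2)\sinh(\eta t)}{t\sinh(\pi t/2)} .
\]
Define $R$ by $1-\hat R=(1+\hat K)^{-1}$, and set $\rho_\infty:=\xi-R*\xi$ and $\varepsilon:=L-R*L$. Then
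\begin{equation}\label{eq:hats}
\hat R(t)=\frac{\sinh((\gamma-\zeta)t/2)}{2\sinh(\gamma t/2)\cosh(\zeta t/2)},\quad
\hat\rho_\infty(t)=\frac1{2\cosh(\zeta t/2)},\quad
\hat\varepsilon(t)=\frac{\pi\sinh(\eta t)}{t\cosh(\zeta t/2)} .
\end{equation}
Write $\nu:=\pi/\zeta$ and $\nu_k:=(2k+1)\nu$. We get $\rho_\infty(x)=1/(2\zeta\cosh\nu x)$ and $\varepsilon(x)=\pi\int_{-\eta}^{\eta}\rho_\infty(x+ir)\,dr$; the case $\eta=\zeta/2$ follows by continuity. Hence, for $x>0$,
\begin{equation}\label{eq:series}
\rho_\infty(x)=\frac1\zeta\sum_{k\ge0}(-1)^ke^{-\nu_kx},\qquad
\varepsilon(x)=2\sum_{k\ge0}(-1)^k\frac{\sin((2k+1)\theta)}{2k+1}e^{-\nu_kx}.
\end{equation}
Set $f_*:=\log a+\int L\rho_\infty$. Since $\hat L$ and $\hat\rho_\infty$ are positive, Parseval's identity gives
\begin{equation}\label{eq:fstar}
f_*>\log a=\log\max\{a,b\}.
\end{equation}

For $y\in L^1(0,\infty)$ and $x>0$, define
\[
\cW y(x):=y(x)-\int_0^\infty R(x-x')y(x')\,dx',\qquad
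\cH_Qy(x):=\int_0^\infty R(2Q+x+x')y(x')\,dx'.
\]

\begin{lemma}\label{lem:outer}
Let $\rho$ solve~\eqref{eq:BE}, and let $y(x):=\rho(Q+x)$ for $x>0$. Then
\begin{equation}\label{eq:WH}
(\cW-\cH_Q)\,y=\rho_\infty(Q+\cdot),
\end{equation}
and
\begin{equation}\label{eq:sD}
\frac12-\int_{-Q}^Q\rho=\frac\pi\gamma\int_0^\infty y,\qquad
f_*-\log a-\int_{-Q}^QL\rho=2\int_0^\infty\varepsilon(Q+x)y(x)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_{\rm in}$ and $\rho_{\rm out}$ be the restrictions of $\rho$ to $[-Q,Q]$ and to its complement, extended by zero. Equation~\eqref{eq:BE} reads $\rho_{\rm in}+K*\rho_{\rm in}+\rho_{\rm out}=\xi$. Applying $F\mapsto F-R*F$ gives
\[
\rho_{\rm in}+\rho_{\rm out}-R*\rho_{\rm out}=\rho_\infty .
\]
Evaluating at $Q+x$ and using that $\rho$ is even gives~\eqref{eq:WH}. Integrating over $\R$ gives the first identity in~\eqref{eq:sD}, because $1-\hat R(0)=\pi/(2\gamma)$ and $\int\rho_\infty=\frac12$. Integrating against $L$ gives the second.
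\end{proof}

\section{The behaviour of the free energy}

In this section we prove Theorem~\ref{thm:6v}. Operators act on $L^1(0,\infty)$, and error terms for operators are in operator norm. We write
\[
\chi_\lambda(x):=e^{-\lambda x},\qquad\langle F,y\rangle:=\int_0^\infty Fy,\qquad\Pi_\lambda y:=\langle\chi_\lambda,y\rangle\chi_\lambda .
\]

\subsection{The half-line operator}

The next lemma is a case of Krein's factorization~\cite{Kre62}. We include the short proof.

\begin{lemma}\label{lem:factor}
The operator $\cW$ has a bounded inverse $\cG$. There is a function $g\colon[0,\infty)\to(0,\infty)$, with $g(0)^2=2\gamma/\pi$, such that
\[
\langle\chi_\lambda,\cG\chi_{\lambda'}\rangle=\frac{g(\lambda)g(\lambda')}{\lambda+\lambda'}\qquad\text{for all }\lambda\ge0,\ \lambda'>0 .
\]
\end{lemma}

\begin{proof}
The function $\log(1+\hat K)$ is real, even and Schwartz. It therefore equals $\hat\ell$ for a real, even, integrable $\ell$. Let $\ell_+$ and $\ell_-$ be the parts of $\ell$ on the positive and negative half-lines. Let $\cT_\pm y$ be the restriction of $\ell_\pm*y$ to $(0,\infty)$.

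In the convolution algebra, $1-R=\exp(-\ell_-)*\exp(-\ell_+)$. Convolution with $\ell_+$ preserves functions supported on $(0,\infty)$. The restriction of $\ell_-*F$ to $(0,\infty)$ depends only on the restriction of $F$. Hence $\cW=e^{-\cT_-}e^{-\cT_+}$, and its inverse is $\cG=e^{\cT_+}e^{\cT_-}$.

Put $\tilde\ell(\lambda):=\langle\chi_\lambda,\ell_+\rangle$. Direct integration gives
\[
\cT_-\chi_{\lambda'}=\tilde\ell(\lambda')\chi_{\lambda'},\qquad
\langle\chi_\lambda,\cT_+y\rangle=\tilde\ell(\lambda)\langle\chi_\lambda,y\rangle .
\]
The formula follows with $g:=e^{\tilde\ell}$. Finally, $g(0)^2=e^{\hat\ell(0)}=1+\hat K(0)=2\gamma/\pi$.
\end{proof}

\subsection{The influence of the second endpoint}

Set $w:=e^{-\nu Q}$ and $\mu:=2\pi/\gamma$. Note that $2\mu/\nu=p-2$. According to the three cases of Theorem~\ref{thm:6v}, define
\begin{equation}\label{eq:delta}
\delta:=\begin{cases}
0&\text{if }p\in4\Z+2,\\[2pt]
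\frac4{\pi\gamma}\,w^{p-2}\log(1/w)&\text{if }p\in4\Z,\\[2pt]
-\frac1\gamma\cot(\pi p/4)\,w^{p-2}&\text{if }p\notin2\Z .
\end{cases}
\end{equation}
When $\delta=0$, an error term $o(\delta)$ is understood to vanish identically.

\begin{lemma}\label{lem:hankel}
There is an operator-valued function $\cH^0$, analytic near $0$ and with $\cH^0(0)=0$, such that
\[
\cH_Q=\cH^0(w^2)+\delta\,\Pi_\mu+o(\delta)\qquad\text{as }Q\to\infty .
\]
\end{lemma}

\begin{proof}
A term $e^{-\lambda x}$ in $R(x)$ contributes $e^{-2\lambda Q}\Pi_\lambda$ to $\cH_Q$. Also $\|\Pi_\lambda\|=1/\lambda$ and $e^{-2\nu_kQ}=(w^2)^{2k+1}$.

Suppose first that $\gamma=\pi/n$ for an integer $n\ge2$, so that $\zeta=(n-1)\gamma$. By~\eqref{eq:hats},
\[
\hat R(t)=-\hat\rho_\infty(t)\frac{\sinh((n-2)\gamma t/2)}{\sinh(\gamma t/2)}=-\hat\rho_\infty(t)\sum_je^{j\gamma t/2},
\]
where $j$ runs over the $n-2$ values $n-3,n-5,\dots,3-n$. Since $|j|\gamma/2<\zeta/2$, we obtain $R(x)=-\sum_j\rho_\infty(x+ij\gamma/2)$. For $x>0$ this is a series $\sum_kr_ke^{-\nu_kx}$ with bounded coefficients. The claim holds with $\cH^0(z):=\sum_kr_kz^{2k+1}\Pi_{\nu_k}$.

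Now suppose that $\pi/\gamma$ is not an integer. The poles of $\hat R$ in the upper half-plane are among the points $i\nu_k$ and the positive integer multiples of $i\mu$. Those below $i\mu$ are simple. In every horizontal strip, $\hat R$ decays exponentially at infinity. Choose $\mu'>\mu$ so that no pole has imaginary part in $(\mu,\mu']$, and move the contour in $R(x)=\frac1{2\pi}\int e^{itx}\hat R(t)\,dt$ to $\operatorname{Im}t=\mu'$. For $x>0$ this gives
\[
R(x)=\sum_{k\colon\nu_k<\mu}r_ke^{-\nu_kx}+(r+r'x)e^{-\mu x}+O(e^{-\mu'x}),
\]
with real coefficients. Let $\cH^0(z)$ be the polynomial $\sum_{\nu_k<\mu}r_kz^{2k+1}\Pi_{\nu_k}$. The remainder contributes $O(e^{-2\mu'Q})=o(w^{p-2})$ to $\cH_Q$.

It remains to examine the pole at $i\mu$. Put $\psi:=\zeta\mu/2=\pi p/4-\pi/2$. At $t=i\mu$:
\begin{itemize}
\item the numerator of $\hat R$ equals $i\sin\psi$, which is non-zero;
\item $\sinh(\gamma t/2)$ vanishes and has derivative $-\gamma/2$;
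\item $\cosh(\zeta t/2)$ equals $\cos\psi$ and has derivative $\frac{i\zeta}2\sin\psi$.
\end{itemize}
If $p\notin2\Z$, then $\cos\psi\ne0$ and the pole is simple. In this case $r'=0$ and $r=\gamma^{-1}\tan\psi=-\gamma^{-1}\cot(\pi p/4)$. The contribution to $\cH_Q$ is $\delta\,\Pi_\mu$.

If $p\in4\Z$, then $\cos\psi=0$ and $\hat R(t)\sim-\frac2{\zeta\gamma}(t-i\mu)^{-2}$, so $r'=2/(\zeta\gamma)$. The contribution to $\cH_Q$ is
\[
2r'Qe^{-2\mu Q}\,\Pi_\mu+O(e^{-2\mu Q})=\delta\,\Pi_\mu+o(\delta),
\]
where we used $Q=(\zeta/\pi)\log(1/w)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:6v}}

Denote the left-hand sides of the two identities in~\eqref{eq:sD} by $s_Q$ and $D_Q$. By~\eqref{eq:series},
\[
\rho_\infty(Q+\cdot)=\frac w\zeta A(w^2),\qquad\varepsilon(Q+\cdot)=2w\sin\theta\,B(w^2).
\]
Here $A$ and $B$ are analytic in the unit disc, with values in $L^1$ and $L^\infty$ respectively, and $A(0)=B(0)=\chi_\nu$.

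By Lemmas~\ref{lem:factor} and~\ref{lem:hankel}, the operator $\cW-\cH_Q$ is invertible for large $Q$, and the function $Y(z):=(\cW-\cH^0(z))^{-1}A(z)$ is analytic near $0$ with $Y(0)=\cG\chi_\nu$. The resolvent identity applied to~\eqref{eq:WH} gives
\[
y=\frac w\zeta\Big(Y(w^2)+\delta\,\cG\Pi_\mu\cG\chi_\nu+o(\delta)\Big).
\]
Define the analytic functions
\[
S(w):=\frac{\pi w}{\gamma\zeta}\langle\chi_0,Y(w^2)\rangle,\qquad
E(w):=\frac{4w^2\sin\theta}\zeta\langle B(w^2),Y(w^2)\rangle .
\]
The first is odd and the second is even. By Lemma~\ref{lem:factor},
\[
S(w)\sim\frac{g(0)g(\nu)}\gamma\,w,\qquad E(w)\sim\frac2\pi g(\nu)^2\sin\theta\,w^2\qquad\text{as }w\to0 .
\]
The same lemma gives, for $\lambda\ge0$,
\[
c_\lambda:=\frac{\langle\chi_\lambda,\cG\Pi_\mu\cG\chi_\nu\rangle}{\langle\chi_\lambda,\cG\chi_\nu\rangle}
=g(\mu)^2\frac{\lambda+\nu}{(\lambda+\mu)(\mu+\nu)} .
\]
Substituting the expansion of $y$ in~\eqref{eq:sD}, we find
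\begin{equation}\label{eq:two}
s_Q=S(w)\big(1+c_0\delta+o(\delta)\big),\qquad D_Q=E(w)\big(1+c_\nu\delta+o(\delta)\big).
\end{equation}

For large $Q$, both $s_Q$ and $D_Q$ are continuous in $Q$, because the operator and the right-hand side of~\eqref{eq:WH} are. By~\eqref{eq:two} they are positive and tend to $0$. The map $Q\mapsto s_Q$ is injective there by the uniqueness of $Q(m)$. Consequently $Q(m)$ is continuous for $m$ slightly below $\frac12$, and tends to infinity as $m\uparrow\frac12$. Proposition~\ref{prop:BA} now shows that $f$ is continuous near $\frac12$, that $f(\frac12)=f_*$, and that $D(s_Q)=D_Q$.

We eliminate $w$. Since $S'(0)\ne0$, the function $P:=E\circ S^{-1}$ is analytic and even near $0$. Using $g(0)^2=2\gamma/\pi$, we get $P(s)=\gamma\sin\theta\,s^2+O(s^4)$. The first part of~\eqref{eq:two} implies $P(s_Q)=E(w)(1+2c_0\delta+o(\delta))$. Therefore
\begin{equation}\label{eq:final}
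D(s_Q)-P(s_Q)=P(s_Q)\big((c_\nu-2c_0)\delta+o(\delta)\big).
\end{equation}
The coefficient in~\eqref{eq:final} is strictly negative:
\[
c_\nu-2c_0=2\nu g(\mu)^2\Big(\frac1{(\mu+\nu)^2}-\frac1{\mu(\mu+\nu)}\Big)=-\frac{2\nu^2g(\mu)^2}{\mu(\mu+\nu)^2}.
\]
Inserting~\eqref{eq:delta} and $w\sim s_Q/S'(0)$ in~\eqref{eq:final} proves the three statements for $s>0$. They extend to $s<0$ because $D$ and $P$ are even. \qed

\section{The behaviour of the surface tension}

We first express $f$ in terms of $\sigma$. The argument is a standard comparison of boundary conditions.

\begin{lemma}\label{lem:min}
Let $-1<\Delta<1$. For all $m$ sufficiently close to $\frac12$,
\[
f(m)=-\inf_{v\in(0,1)}\sigma(m,v).
\]
\end{lemma}

\begin{proof}
The infimum is a finite convex function of $m$, and $f$ is continuous near $\frac12$. So it suffices to treat rational $m\ne\frac12$. By~\eqref{eq:fstar} we may also assume that $f(m)>\log\max\{a,b\}$. Throughout the proof, $N$ is even and $n:=mN$ is an integer.

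\emph{Lower bound on $f$.} Let $v\in(0,1)$ be rational, let $u=(m,v)$, and take $N$ with $vN\in\Z$. The boundary values $\lfloor u\cdot x\rfloor$ have equal increments on opposite sides of the box. Stacking $k$ configurations counted by $Z_N(u)$ therefore gives a configuration on the torus, whence $Z^{(n)}_{N,kN}\ge Z_N(u)^k$. Letting $k\to\infty$ and then $N\to\infty$ gives $f(m)\ge-\sigma(m,v)$. This extends to all $v\in(0,1)$ by the continuity of $\sigma$.

\emph{Upper bound on $f$.} Cut the torus along one row and one column of edges. There are at most $2^{N+M}$ arrow patterns on the cut. So one of them defines boundary values on the $N\times M$ rectangle whose partition function $Z$ satisfies
\begin{equation}\label{eq:pigeon}
Z\ge2^{-N-M}Z^{(n)}_{N,M}.
\end{equation}
These boundary values have equal increments on opposite sides, and their slope is $u=(m,v)$ for some $v\in[0,1]$.

If $v\in\{0,1\}$, then all vertical increments are forced and no face has weight $c$, so $Z\le\max\{a,b\}^{NM}$. By~\eqref{eq:pigeon} and our assumption on $f(m)$, this is impossible when $N$ is large and $M$ is large in terms of $N$. We may thus assume $v\in(0,1)$.

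Tile the plane with copies of the rectangle, all with this boundary pattern. Any choice of fillings gives a height function $G$ with $G(0)=0$ and $|G(x)-u\cdot x|\le N+M$. On a large box $\{0,\dots,J\}^2$, let $d(x)$ be the graph distance to the boundary. Let $\tau:=\min\{m,1-m,v,1-v\}$ and define
\[
H(x):=\max\Big\{\lfloor u\cdot x-\tau d(x)\rfloor,\ \min\big\{G(x),\lfloor u\cdot x+\tau d(x)\rfloor\big\}\Big\}.
\]
The functions $u\cdot x\pm\tau d(x)$ have increments in $[0,1]$, so their integer parts are height functions. Maxima and minima of height functions are height functions, and hence so is $H$. It equals $\lfloor u\cdot x\rfloor$ on the boundary, and it equals $G$ wherever $\tau d(x)\ge N+M+1$.

Now vary the fillings of the rectangles contained in the latter region, keeping the other fillings fixed. These rectangles cover all but $O(J)$ faces of the box. Thus $Z_J(u)\ge Z^{J^2/(NM)}e^{-O(J)}$, with constants that do not depend on $J$. Letting $J\to\infty$ and using~\eqref{eq:pigeon},
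\[
-\sigma(m,v)\ge\tfrac1{NM}\log Z^{(n)}_{N,M}-\big(\tfrac1N+\tfrac1M\big)\log2 .
\]
Bound the left-hand side by its supremum over $v$, and let $M\to\infty$ and then $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sigma}]
Let $k:=\lceil p\rceil\ge3$, and assume that $\sigma$ is $C^k$ near $u_*$.

By convexity and~\eqref{eq:sym}, the point $u_*$ minimizes $\sigma$. Lemma~\ref{lem:min} then gives $\sigma(u_*)=-f(\frac12)$. Applying that lemma in each coordinate, as~\eqref{eq:sym} allows, we get for small $(s_1,s_2)$
\[
\sigma(u_*+(s_1,s_2))-\sigma(u_*)\ge\max\{D(s_1),D(s_2)\}.
\]
Since $D(s)\sim\gamma\sin\theta\,s^2$, the Hessian of $\sigma$ at $u_*$ is positive definite.

By the implicit function theorem, there is a $C^{k-1}$ function $v(m)$, defined near $\frac12$, with $v(\frac12)=\frac12$ and $\partial_2\sigma(m,v(m))=0$. By convexity, $v(m)$ attains the infimum in Lemma~\ref{lem:min}. Hence $f'(m)=-\partial_1\sigma(m,v(m))$, which is $C^{k-1}$. So $f$ is $C^k$ near $\frac12$.

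It follows that $D(s)-P(s)=T(s)+o(|s|^k)$ for an even polynomial $T$. As $k\ge p$, Theorem~\ref{thm:6v} makes $T$ asymptotic to a non-zero multiple either of $|s|^p$ with $p\notin2\Z$, or of $|s|^p\log(1/|s|)$. Neither is possible for an even polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The weights $a=e^{-\beta}$ and $b=c=1$ have $\Delta=e^{-\beta}/2\in(0,\frac12)$. Thus $\pi/\gamma\in(2,3)$ is not an integer, and $p\in(6,10)$.

The linear map of Lemma~\ref{lem:brick} sends $(0,\frac12)$ to $u_*$. Hence $(0,\frac12)\in U_{\Phi_\beta}$, and Corollary~\ref{cor:sigma} shows that $\sigma_{\Phi_\beta}$ is not $C^{\lceil p\rceil}$ near this slope. The slope is not in $\tilde\cL$, because $(0,\frac12)\cdot(1,1)=\frac12$.

Finally, if $\beta\ge\log3$, then $\Delta\le\frac16<\cos(4\pi/9)$, and so $p<7$.
\end{proof}

\section{Discussion and open questions}\label{sec:open}

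\textbf{Other rational slopes.} The heuristic explanation of Theorem~\ref{thm:6v} does not use solvability. At a rational slope, the effective Gaussian description of the surface contains a periodic potential. If this potential has scaling dimension $x>2$, it cannot localize the surface, but it should add a term of order $|s|^{2x-2}$ to the surface tension. Here $x=2\pi/\gamma$. We know of no reason for the amplitudes of these terms to vanish in a general model, but we have no proof that they are non-zero.

\begin{question}
Is there a simply attractive potential whose surface tension fails to be $C^\infty$ at a dense set of slopes?
\end{question}

\noindent\textbf{Optimal regularity.} Our examples realize every exponent in $(6,10)$. This leaves room for a weaker form of the conjecture.

\begin{question}
What is the largest $k$ such that $\sigma_\Phi$ is $C^k$ on $U_\Phi\setminus\tilde\cL$ for every simply attractive potential $\Phi$? By Theorem~\ref{thm:main}, it is at most $6$.
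\end{question}

\noindent\textbf{Potentials without hard constraints.} The potential $\Phi_\beta$ takes the value $+\infty$, and our argument depends on its exact solution. It gives no information on isotropic finite potentials.

\begin{question}
Is the surface tension of the solid-on-solid model, or of the discrete Gaussian model, singular at half-integer slopes?
\end{question}

\end{document}
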